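\documentclass{article}
\usepackage{amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{fait}[lem]{Fact}
\newtheorem{hyp}[lem]{Hypothesis}

\newcommand{\proof}{\noindent{\bf Proof.}~}
\newcommand{\qed}{\ \hfill$\square$\bigskip}
\newcommand{\rk}{\mathrm{rk}\,}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\renewcommand{\o}{^\circ}

\title{Zassenhaus groups and triply transitive groups of finite Morley rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an infinite Zassenhaus group of finite Morley rank, split or not, is $\PGL_2$ of an algebraically closed field. We reach the same conclusion for infinite triply transitive groups when the stabilizer of three points involves no bad group and no bad field, and we describe a minimal counterexample in general. The main tool is a form of the Bender method for permutation groups.
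\end{abstract}

\tableofcontents

\section{Introduction}

The determination of the finite Zassenhaus groups was one of the first steps in the classification of the finite simple groups. The finite triply transitive groups, on the other hand, are known only as a consequence of that classification. Among infinite groups of finite Morley rank both classes are expected to reduce to one example, the group $\PGL_2(K)=\PSL_2(K)$ acting on the projective line over an algebraically closed field $K$. We call this action {\em standard}.

For Zassenhaus groups this is a conjecture going back to Nesin (see \cite[Chapter 11]{BN}), and we prove it.

\begin{theo}\label{ThZ}
An infinite Zassenhaus group of finite Morley rank is standard.
\end{theo}

Most of the paper concerns triply transitive groups.

\begin{theo}\label{Th3}
Let $G$ be an infinite triply transitive group of finite Morley rank, and $D$ the stabilizer of three points. If every definable connected section of $D$ without involutions is nilpotent, then $G$ is standard.
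\end{theo}

Nothing is assumed about the stabilizers of one or two points, and $D$ need not be solvable. A minimal nonnilpotent section without involutions is either a bad group or a solvable group, and in the second case Zilber's field theorem produces a bad field. So the hypothesis holds when $D$ involves neither, and of course when $D\o$ is nilpotent.

We have not been able to remove this hypothesis, and the classification of all triply transitive groups remains open. What we prove unconditionally is the following, from which Theorem \ref{Th3} follows at once.

\begin{theo}\label{ThMin}
Every nonstandard infinite triply transitive group of finite Morley rank has a connected nonstandard subaction $(G,X)$ with the following properties.
\begin{itemize}
\item[$(1)$] The Sylow $2$-subgroups of $G$ are those of $\PGL_2(\mathbb{C})$, and each involution fixes exactly two points.
\item[$(2)$] The stabilizer $D$ of three points fixes only finitely many points.
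\item[$(3)$] $D\o$ is not nilpotent.
\end{itemize}
\end{theo}

The method comes from the Uniqueness Theorem of Deloro and Jaligot \cite[\S4.1]{DJ}, their version of the Bender method. They take a maximal intersection of two unipotent subgroups, enlarge it by the normalizer condition, and conclude because its normalizer is solvable. Our normalizers need not be solvable. However, they act on the fixed set of the intersection, and the normalizer condition can be applied in the stabilizer of {\em every} triple of that set. This replaces local solvability. We use it once for $2$-subgroups (Lemma \ref{Bender2}) and once for nilpotent stabilizers (Theorem \ref{Uniq}).

\medskip\noindent
{\em Terminology.}
A {\em Zassenhaus group} is a doubly transitive group in which the stabilizer of two points is nontrivial and that of three points is trivial. A {\em subaction} of a triply transitive group $(G,X)$ is a triply transitive group induced by a definable subgroup of $G$ on an infinite definable subset of $X$. Its three-point stabilizer is a section of that of $G$. A {\em bad group} is a nonsolvable connected group whose proper definable connected subgroups are nilpotent. A {\em bad field} is a field with an infinite proper definable multiplicative subgroup.

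\medskip\noindent
{\em Historical remarks.}
Knop classified the doubly transitive actions of algebraic groups \cite{Kn}. Hrushovski treated actions on strongly minimal sets \cite{Hr}, and Nesin the sharply triply transitive groups \cite{Ne}, that is, the case $D=1$ of Theorem \ref{Th3}. The earlier identification theorems known to us assume that a point stabilizer splits. This is so for the work of Delahan and Nesin on Zassenhaus groups \cite{DN}, and for that of De Medts and Tent \cite{DT} and Wiscons \cite{Wi} on Moufang sets. The splitting problem is open even for sharply doubly transitive groups; see the survey \cite{Te}. We assume no splitting.

Several devices are borrowed. Altınel, Berkman and Wagner \cite{ABW} use generosity to put a torus in a point stabilizer. Lemma \ref{Bray} is the covariant map argument of \cite{BBC}, and Lemma \ref{Factor} is a computation with midpoints in the manner of \cite{Po2}. Choosing a maximal $2$-subgroup with too many fixed points is classical in finite permutation groups. The last step of Theorem \ref{Ident} is close to \cite{DT}.

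\medskip\noindent
{\em Organization of the paper.}
Section \ref{SBack} collects background. Section \ref{S2tr} deals with doubly transitive groups and contains the proof of Theorem \ref{ThZ}, which is short. Section \ref{SLoc} is the local analysis, and shows that in a minimal counterexample no involution fixes three points. Section \ref{SUniq} completes the proof of Theorem \ref{ThMin}.

\medskip\noindent
{\em Notations and background.}
Groups and actions are definable in a structure of finite Morley rank, and \cite{BN} is our general reference. We write $d(A)$ for the definable hull of $A$ and $\Fix(A)$ for its set of fixed points. The setwise and pointwise stabilizers of a set $Y$ are $G_Y$ and $G_{(Y)}$, while $G_{x,y}$ fixes both $x$ and $y$. A triple consists of distinct points, and $G_\tau$ is the pointwise stabilizer of the triple $\tau$.

By the Baldwin--Saxl condition the groups $G_{(Y)}$ are uniformly definable. Hence so are the sets $\Fix(A)$, and by stability they satisfy the descending chain condition. If $G$ is $k$-transitive on an infinite set $X$ with $k\geq 2$, then $G\o$ is transitive, so $X$ has degree $1$ and $G\o$ is $k$-transitive.

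\begin{fait}\label{Witt}
{\bf (Witt)} Let $G$ be $k$-transitive, $D$ the stabilizer of $k$ points, and $Q\leq D$. If every conjugate of $Q$ contained in $D$ is $D$-conjugate to $Q$, then $N(Q)$ is $k$-transitive on $\Fix(Q)$.
\end{fait}

\section{Background}\label{SBack}

\subsection{Sylow $2$-subgroups and tori}

A {\em $2$-torus} is a divisible abelian $2$-group, and a {\em decent torus} is the definable hull of a divisible abelian torsion group. A {\em $p$-unipotent} group is a definable connected nilpotent $p$-group of bounded exponent. A group is $U_2^\perp$ if it has no nontrivial $2$-unipotent subgroup.

\begin{fait}\label{Sylow}
{\bf \cite{BP,PW,BN}} Let $G$ be a group of finite Morley rank.
\begin{itemize}
\item[$(1)$] Its Sylow $2$-subgroups are conjugate and locally finite, satisfy the normalizer condition, and have nontrivial center if nontrivial. Each is a finite extension of a central product of a $2$-unipotent group and a $2$-torus of finite Pr\"ufer rank.
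\item[$(2)$] If $P$ is one of them and $N\trianglelefteq G$ is definable, then $P\cap N$ and $PN/N$ are Sylow $2$-subgroups of $N$ and $G/N$.
\item[$(3)$] Two nonconjugate involutions commute with a third one.
\end{itemize}
\end{fait}

So the property $U_2^\perp$ passes to definable sections, and a $U_2^\perp$ group has finitely many classes of involutions. A definable group containing an element which exchanges two points has an involution.

\begin{fait}\label{Conn}
Let $G$ be a nontrivial connected group of finite Morley rank.
\begin{itemize}
\item[$(1)$] {\bf \cite{BBC}} Every element has an infinite centralizer. If $G$ has an involution, its Sylow $2$-subgroups are infinite.
\item[$(2)$] {\bf \cite{Ch,AB}} If $S$ is a decent torus or a $2$-torus, then $C(S)=N\o(S)$ is connected, and the union of its conjugates is generic. Maximal decent tori are conjugate.
\item[$(3)$] {\bf \cite{BC}} If $G$ is $U_2^\perp$, then every $2$-element lies in a $2$-torus, and a maximal $2$-torus contains every $2$-element of its centralizer.
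\end{itemize}
\end{fait}

\subsection{Nilpotent groups}

\begin{fait}\label{Nilp}
{\bf \cite{BN}} The following hold in groups of finite Morley rank.
\begin{itemize}
\item[$(1)$] A connected nilpotent group has a unique maximal decent torus. If this is trivial, the group is the direct product of finitely many $p$-unipotent groups and a definable torsion-free group.
\item[$(2)$] In a nilpotent group, a definable subgroup of infinite index has infinite index in its normalizer.
\item[$(3)$] A nilpotent-by-finite $p$-group of bounded exponent is nilpotent.
\item[$(4)$] A connected solvable group has a unique maximal $p$-unipotent subgroup.
\end{itemize}
\end{fait}

\begin{lem}\label{Vectors}
If a group of finite Morley rank acts on a connected elementary abelian $p$-group $N$, then $C_N(h)$ is trivial or infinite for each of its elements $h$.
\end{lem}
\proof
Otherwise $h-1$ is onto with a nontrivial finite kernel. The groups $C_N(h^{p^r})=\ker(h-1)^{p^r}$ then increase strictly. But the descending chain $d(h^{p^r})$ is eventually constant.
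\qed

\subsection{Fields and algebraic groups}

\begin{fait}\label{Alg}
The following hold in a structure of finite Morley rank.
\begin{itemize}
\item[$(1)$] {\bf \cite[Chapter 8]{BN}} An infinite definable division ring is an algebraically closed field. It has no proper infinite definable subfield and no nontrivial definable group of automorphisms. A connected definable group of automorphisms of a simple algebraic group is inner.
\item[$(2)$] {\bf \cite{Wa}} The multiplicative group of an infinite field of positive characteristic is a decent torus.
\item[$(3)$] {\bf \cite{Po1}} A proper definable subgroup of $\PGL_2(K)$ is solvable-by-finite.
\item[$(4)$] {\bf \cite{AC}} A definable perfect central extension of $\PSL_2(K)$ is $\SL_2(K)$ or $\PSL_2(K)$.
\item[$(5)$] {\bf \cite{ABC}} A simple group with a nontrivial $2$-unipotent subgroup is algebraic over a definable field of characteristic $2$.
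\end{itemize}
\end{fait}

\begin{fait}\label{Perm}\
\begin{itemize}
\item[$(1)$] {\bf \cite{Kn}} A simple algebraic group acting doubly transitively on the cosets of a proper closed subgroup is $\PGL_{m+1}(K)$ acting on $\PP^m(K)$.
\item[$(2)$] {\bf \cite{Ne}} An infinite sharply triply transitive group of finite Morley rank is standard.
\item[$(3)$] {\bf \cite{ABW}} If the involutions of an infinite sharply doubly transitive group of finite Morley rank have no fixed points, then together with $1$ they form a regular normal subgroup.
\end{itemize}
\end{fait}

\begin{lem}\label{SubPGL}
Let $\mathrm{char}\,K\neq2$, and let $E\leq\PGL_2(K)$ be definable. Suppose that each point of $\PP^1(K)$ is fixed by an involution of $E$. Then $E=\PGL_2(K)$, or $E$ is the full stabilizer of a pair of points, or $E$ fixes a point and contains all translations fixing that point.
\end{lem}
\proof
$E$ is infinite. If it is proper, then $E\o$ is solvable and so fixes exactly one or two points. If it fixes only $\infty$, then $E$ contains all maps $x\mapsto 2y-x$. If it fixes $0$ and $\infty$, then $E$ contains all maps $x\mapsto y^2/x$.
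\qed

\begin{lem}\label{Cover}
Let a $U_2^\perp$ group $N$ act on $Y=\PP^1(K)$ and induce $\PGL_2(K)$. Let $P$ be a Sylow $2$-subgroup of the kernel. Then $C_N\o(P)$ induces $\PGL_2(K)$, and it contains a $2$-torus $T_Y$ of Pr\"ufer rank $1$ and a $2$-element $w$ such that:
\begin{itemize}
\item[$(1)$] $T_Y$ induces the $2$-torus of the group of homotheties $x\mapsto\lambda x$;
\item[$(2)$] $w$ exchanges $0$ and $\infty$ and inverts $T_Y$;
\item[$(3)$] $|T_Y\cap P|\leq 2$, and $T_YP$ is a Sylow $2$-subgroup of $N_{0,\infty}$.
\end{itemize}
\end{lem}
\proof
By a Frattini argument $N\o_N(d(P))$ induces $\PGL_2(K)$. It centralizes the decent torus $d(P)\o$ and the finite group $d(P)/d(P)\o$, so its derived subgroup centralizes $P$. Hence $M=C\o_N(P)$ induces $\PGL_2(K)$.

The $2$-elements of $M$ in the kernel lie in $P$, so they are central in $M$. Take a Sylow $2$-subgroup $\Sigma$ of $M$ stabilizing $\{0,\infty\}$, an element $w\in\Sigma$ exchanging these points, and $T_Y=[\Sigma\o,w]$. As $w^2$ is central, $w$ inverts $T_Y$. The group $T_Y$ is a homomorphic image of $\Sigma\o/(\Sigma\o\cap P)$ and satisfies $(1)$. Finally $T_Y\cap P$ is both inverted and centralized by $w$, and $T_YP$ covers Sylow $2$-subgroups of the kernel and of the image of $N_{0,\infty}$.
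\qed

\subsection{Involutions}

A definable abelian group without involutions is uniquely $2$-divisible. A definable involutory automorphism of a connected group with finitely many fixed points is the inversion \cite{BN}.

\begin{lem}\label{Bray}
Let $j$ be a definable involutory automorphism of a connected group $H$. If $C_H(j)$ is not connected, then for $h$ in a generic subset of $H$ some involution of $H$ is centralized by both $j$ and $j^h$.
\end{lem}
\proof
Suppose that the set of $h$ with no such involution is generic. It is invariant under left multiplication by $C_H(j)$. For $h$ in this set put $x=jj^h$. The elements of $Z(C_H(x))$ inverted by $j$ form an abelian group which contains $x$ and has no involution. Let $s$ be the square root of $x$ in this group. Then $j^s=j^h$, so $\zeta(h)=hs^{-1}\in C_H(j)$, and $\zeta(ch)=c\,\zeta(h)$ for $c\in C_H(j)$. The preimages under $\zeta$ of the cosets of $C_H\o(j)$ are disjoint generic subsets of $H$, so there is only one coset.
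\qed

\begin{lem}\label{Factor}
Let $D$ be a definable subgroup without four-subgroups. Then its involutions are conjugate in $D$. If $z$ is one of them, and $j$ is an involution normalizing $D$ and commuting with $z$, then
$$D=C_D(z)\,C_D(jz)\,C_D(j).$$
\end{lem}
\proof
Let $u,v\in D$ be involutions. An involution of $d(uv)$ would commute with both, and so would equal both. Thus $d(uv)$ is uniquely $2$-divisible. If $s\in d(uv)$ is the square root of $uv$, then $u^s=v$, and the involution $m(u,v)=us$ exchanges $u$ and $v$. It is the only involution $m\in D$ doing so, because $(um)^2=uv$ and $d(um)$ is uniquely $2$-divisible.

Let $g\in D$ and $u=z^g$. By uniqueness $m=m(u,u^j)$ commutes with $j$, so $m=z^b$ with $b\in d(zm)\leq C_D(j)$. Put $v=u^{b^{-1}}$. Then $m(v,v^j)=z$, so $v$ commutes with $jz$, and $v=z^c$ with $c\in C_D(jz)$. Hence $z^g=z^{cb}$.
\qed

The next lemma is of a familiar kind (compare \cite{ABC}); we include a proof.

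\begin{lem}\label{U2acts}
A $2$-unipotent group $P$ acting definably on a connected $U_2^\perp$ group $N$ centralizes it.
\end{lem}
\proof
Take a counterexample with $\rk N$ minimal. We may assume that $P$ is faithful, infinite and elementary abelian. If $P$ centralizes a definable normal subgroup $M$ of $N$ and also $N/M$, then for $x\in N$ the map $a\mapsto[x,a]$ is a homomorphism from $P$ to $M$, and so is trivial. If $N$ is abelian, then $[N,P]$ is $2$-unipotent by Fact \ref{Nilp}$(4)$, and so is trivial. Hence $Z(N)$ is finite, and after factoring it out we may assume $Z(N)=1$.

Let $\Gamma=NP$ be the resulting group of automorphisms of $N$. Its maximal $2$-unipotent subgroups are the conjugates of $P$. An involution $c$ normalizes one of them, say $P_c$. It centralizes $P_c$, since $[c,P_c]\leq N\cap P_c$ is finite and connected. By minimality $P_c$ centralizes $C\o_N(c)$, so $P_c$ is normal in $C\o(c)=C\o_N(c)P_c$. Thus $P_c$ is the only conjugate of $P$ normalized by $c$, and commuting involutions have the same $P_c$.

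Choose involutions $a,b\in P$ which are distinct modulo $N$. For $x\in\Gamma$ the involutions $a$ and $b^x$ are not conjugate, so $P=P^x$ by Fact \ref{Sylow}$(3)$. Then $[N,P]\leq N\cap P$ is trivial, a contradiction.
\qed

\section{Doubly transitive groups}\label{S2tr}

\subsection{Genericity}

\begin{lem}\label{Gen}
Let $M$ be a connected group acting on a set. Suppose that, generically, its elements have a finite fixed set with at least $e$ points. Then every decent torus of $M$ fixes at least $e$ points.
\end{lem}
\proof
By Fact \ref{Conn}$(2)$ the torus centralizes such an element. Being connected, it fixes the finite fixed set of that element pointwise.
\qed

\begin{lem}\label{TorusFix}
If a connected group $G$ is doubly transitive on an infinite set, then generically its elements have a finite nonempty fixed set. In particular each decent torus fixes a point.
\end{lem}
\proof
Let $B=G_\infty$. The pairs $(b,y)$ with $b\in B$ fixing $y\neq\infty$ form a set of rank $\rk B$. So generically the elements of $B$ have finite fixed sets. The pairs $(g,x)$ with $\Fix(g)$ finite and containing $x$ therefore form a set of rank $\rk G$, whose projection to $G$ has finite fibers.
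\qed

\begin{lem}\label{Count}
Let $M$ be a connected group acting on an infinite set $Z$. Suppose that for every triple $\tau$, the elements of $M_\tau$ with finitely many fixed points form a set of rank $\rk M_\tau$. Then $M$ has an involution, and every $2$-torus of $M$ fixes three points.
\end{lem}
\proof
Let $f=\rk Z$, and let $O\subseteq Z$ have rank $f$ and degree $1$. On a generic subset of $O^3$ the rank of $M_\tau$ has a constant value $s$. Consider the pairs $(g,\tau)$ with $\tau$ in this subset, $g\in M_\tau$, and $\Fix(g)$ finite. They form a set of rank $3f+s$ which projects to $M$ with finite fibers. On the other hand $\rk M-s=\rk\tau^M\leq 3f$.

So $\rk M=3f+s$. The projection is generic, and Lemma \ref{Gen} applies with $e=3$. Moreover the orbits $\tau^M$ have rank $3f$, so one of them contains a generic subset of $O^3$. It meets its image under a transposition of coordinates, so some element of $M$ exchanges two points.
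\qed

\subsection{Unipotent $2$-subgroups}

\begin{prop}\label{Even}
Let $G$ be connected, faithful and doubly transitive on an infinite set, with no regular normal definable subgroup. Then $G$ is $U_2^\perp$, or it is $\PGL_{m+1}(K)$ acting on $\PP^m(K)$.
\end{prop}
\proof
A minimal normal definable subgroup $N$ is infinite, connected and transitive. It is not regular, so $C(N)=1$, and $N$ is simple because $G$ is connected. Suppose that $G$ is not $U_2^\perp$. Then neither is $N$, by Lemma \ref{U2acts}. By Fact \ref{Alg}, $N$ is algebraic in characteristic $2$ and $G=N$.

A maximal algebraic torus is a decent torus, so by Lemma \ref{TorusFix} it lies in a point stabilizer $B$. Its $B$-conjugates generate a nontrivial proper closed subgroup, whose normalizer is closed, proper, and contains the maximal subgroup $B$. So $B$ is closed, and Fact \ref{Perm}$(1)$ applies.
\qed

\subsection{Zassenhaus groups}

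\noindent{\bf Proof of Theorem \ref{ThZ}.}
Let $(G,X)$ be the group and $H=G_{0,\infty}$. Suppose $N$ is a regular normal definable subgroup. It is connected, and for $1\neq h\in H$ the group $C_N(h)$ has order $2$. As the nontrivial elements of $N$ are conjugate, $N$ has exponent $2$, contrary to Lemma \ref{Vectors}. So there is no such $N$.

If $H\cap G\o=1$, then $H$ centralizes the unique involution of $G\o$ exchanging $0$ and $\infty$. This involution has at most one fixed point, which $H$ would fix. So it has none, and Fact \ref{Perm}$(3)$ gives a contradiction. Hence $G\o$ is a Zassenhaus group. It suffices to show that $G\o$ is standard, as it is then triply transitive and equal to $G$. So assume that $G$ is connected. By Proposition \ref{Even} we may assume that it is $U_2^\perp$.

A nontrivial element of $H$ has an infinite centralizer, which stabilizes $\{0,\infty\}$. So $H$ is infinite, and the elements of $G$ with exactly two fixed points form a generic set. By Fact \ref{Conn}$(1)$ and Lemma \ref{Gen}, $H$ contains an involution $z$.

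For $x\neq0,\infty$ choose $g$ mapping $(x,x^z)$ to $(0,\infty)$. The $H$-class of the involution $z^g\in G_{\{0,\infty\}}$ determines the $C(z)$-orbit of $x$, and there are finitely many such classes. As $C(z)\leq G_{\{0,\infty\}}$, the group $H$ has finitely many orbits on $X\setminus\{0,\infty\}$. They are all regular and $X$ has degree $1$, so there is only one. Fact \ref{Perm}$(2)$ concludes the proof.
\qed

\section{Local analysis}\label{SLoc}

\subsection{The minimal configuration}

If the connected component of a triply transitive group is standard, then the stabilizer of $0,1,\infty$ acts by field automorphisms, and the group is standard by Fact \ref{Alg}$(1)$. So a nonstandard group has a connected nonstandard subaction. Taking one of least rank, we may assume the following for the rest of the paper.

\begin{hyp}
$G$ is connected, faithful and triply transitive on the infinite set $X$, and is not standard. Every subaction of smaller rank is standard; this includes every subaction on a proper subset of $X$.
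\end{hyp}

We write $B=G_\infty$, $H=G_{0,\infty}$, $\hat H=G_{\{0,\infty\}}$ and $D=G_{0,1,\infty}$.

\begin{lem}
$G$ is $U_2^\perp$.
\end{lem}
\proof
Suppose $N$ is a regular normal definable subgroup. Then $B$ is doubly transitive on $N\setminus\{1\}$. The stabilizer of $x$ fixes $x^{-1}$, so $N$ has exponent $2$. Lemma \ref{TorusFix}, applied to $B\o$, now contradicts Lemma \ref{Vectors}. So Proposition \ref{Even} applies, and $\PP^m(K)$ is triply transitive only for $m=1$.
\qed

In particular the fields of standard subactions have characteristic different from $2$, and $G$ has nontrivial $2$-tori.

\begin{prop}\label{TwoPoints}
A maximal $2$-torus $T$ of $G$ fixes exactly two points.
\end{prop}
\proof
Lemma \ref{TorusFix}, applied to $G$ and then to $B\o$, gives two fixed points. Suppose there are three, so that every triple is fixed by a maximal $2$-torus. If $\Fix(T)$ were infinite, then by Fact \ref{Witt} the group $C(T)$ would be triply transitive on it. The induced group would have a nontrivial $2$-torus, contrary to the maximality of $T$. So $\Fix(T)$ is finite.

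Let $S$ be a $2$-torus of maximal Pr\"ufer rank with $\Fix(S)$ infinite, possibly $S=1$. We may assume $S<T$. Put $M=C(S)$. Any three points of $\Fix(S)$ are fixed by a maximal $2$-torus containing $S$, that is, by an $M$-conjugate of $T$. So each $M$-orbit in $\Fix(S)$ meets $\Fix(T)$, and some orbit $O$ is infinite.

Choose $z\in T$ inducing an involution on $O$, with a cycle $\{x,x'\}$ and a fixed point $y$ in $O$. A Sylow $2$-subgroup of $M_{\{x,x',y\}}$ containing $z$ provides a maximal $2$-torus $T'\geq S$ which fixes $x,x',y$ and is normalized by $z$. If $z$ centralized a subtorus $T_1$ with $S<T_1\leq T'$, then the connected group $C(T_1)$ would fix the finite set $\Fix(T_1)$ pointwise, whereas $z$ moves $x$. Also $[z^2,T']$ is a $2$-torus fixing $O$ pointwise, so it lies in $S$. Thus $z$ inverts $T'/S$.

An automorphism of $T'$ of finite order which is trivial on $S$ and on $T'/S$ is trivial. So $z$ is central in $N_M(T')/C(T')$. This group acts on $O\cap\Fix(T')$, and it is transitive by Fact \ref{Witt}. As $z$ fixes $y$, it fixes $x$, a contradiction.
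\qed

\begin{lem}\label{NoTorus}
Suppose that no nontrivial $2$-torus fixes three points, and let $T\leq H$ be a maximal $2$-torus of $G$. Then $T$ is a Sylow $2$-subgroup of $H$, and $T\<j\>$ is a Sylow $2$-subgroup of $G$ for some involution $j\in\hat H\setminus H$ inverting $T$.
\end{lem}
\proof
A Sylow $2$-subgroup $\Sigma\geq T$ of $G$ lies in $\hat H$. By double transitivity $\hat H\setminus H$ contains an involution, so $\Sigma\setminus H$ contains an involution $j$. A nontrivial subtorus of $T$ fixes only $0$ and $\infty$, so its centralizer, being connected, lies in $H$. Hence no element of $\Sigma\setminus H$ centralizes such a subtorus, and $j$ inverts $T$.

If $\Sigma\cap H>T$, then by Fact \ref{Conn}$(3)$ some $r\in\Sigma\cap H$ induces an automorphism of order $2$ on $T$. It inverts a nontrivial subtorus, which $rj$ then centralizes. This is a contradiction.
\qed

\subsection{Circles}

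Our aim in the rest of this section is the following.

\begin{theo}\label{NoInv}
$D$ has no involution.
\end{theo}

Suppose that a Sylow $2$-subgroup $P$ of $D$ is nontrivial. We call the conjugates of $\Fix(P)$ {\em circles}.

\begin{lem}\label{Circles}
Let $Y$ be a circle.
\begin{itemize}
\item[$(1)$] $Y$ is infinite, and $G_Y$ induces a standard group $\PGL_2(K)$ on it.
\item[$(2)$] Each Sylow $2$-subgroup of $G_{(Y)}$ has fixed set $Y$, and is a Sylow $2$-subgroup of $G_\tau$ for every triple $\tau$ in $Y$. No circle properly contains another.
\item[$(3)$] An element fixing a cofinite subset of $Y$ pointwise fixes $Y$ pointwise.
\end{itemize}
\end{lem}
\proof
Put $Q=P\o$ if $P$ is infinite, and $Q=P$ otherwise. In both cases $Q$ lies in a maximal $2$-torus, in the second by Lemma \ref{NoTorus}. This torus acts on $\Fix(Q)$ and fixes only two of its points. Being divisible, it has an infinite orbit there. By Fact \ref{Witt} and minimality, $N(Q)$ induces a standard group on $\Fix(Q)$. As $P$ normalizes $Q$ and fixes three points, $\Fix(P)=\Fix(Q)$. This gives $(1)$, and $(2)$ follows by conjugacy.

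For $(3)$, write $G_{(Y)}=G_{(F)}$ with $F\subseteq Y$ finite. Some translate of $F$ under $G_Y$ lies in the given cofinite set.
\qed

\subsection{Maximal intersections}

\begin{lem}\label{Bender2}
There is a definable set $Z\subseteq X$, infinite and not a circle, such that the group $\Gamma$ induced on $Z$ by $G_Z$ has the following properties.
\begin{itemize}
\item[$(a)$] Any three points of $Z$ lie on a circle contained in $Z$.
\item[$(b)$] For each circle $Y\subseteq Z$, the group $\Gamma_Y$ induces $\PGL_2(K)$ on $Y$, and $\Gamma_{(Y)}$ contains an involution.
\item[$(c)$] If a nontrivial $2$-subgroup of $\Gamma$ fixes three points, then its fixed set is a circle.
\end{itemize}
\end{lem}
\proof
Consider the fixed sets of $2$-subgroups of $G$ which have at least three points and are not circles. One of them is $X$. Let $Z$ be a minimal one, and $Q$ a Sylow $2$-subgroup of $G_{(Z)}$, so that $\Fix(Q)=Z$. For a triple $\tau$ in $Z$, the group $Q$ lies in a Sylow $2$-subgroup of $G_\tau$. This gives $(a)$.

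Let $Y\subseteq Z$ be a circle and $P\geq Q$ a Sylow $2$-subgroup of $G_{(Y)}$. Then $C(P)$ stabilizes $Z$, and induces $\PGL_2(K)$ on $Y$ by Lemma \ref{Cover}. As $Q<P$, the normalizer condition gives a nontrivial $2$-subgroup $N_P(Q)/Q$ of $\Gamma_{(Y)}$. This gives $(b)$.

A $2$-subgroup of $\Gamma$ lifts to a $2$-subgroup of $G_Z$ containing $Q$. So $(c)$ follows from the minimality of $Z$.
\qed

Through Lemma \ref{RankTwo}, circles are contained in $Z$, and stabilizers and centralizers are taken in $\Gamma$. Given a circle $Y$, we let $P$ be a Sylow $2$-subgroup of $\Gamma_{(Y)}$, and take $T_Y$ and $w$ from Lemma \ref{Cover}. By $(c)$, every nontrivial element of $P$ has fixed set $Y$. Let $\theta\in T_Y$ induce $x\mapsto-x$. Note that:
\begin{itemize}
\item[$(*)$] a $2$-element of $\Gamma_Y$ fixing two points of $Y$ lies in a $\Gamma_Y$-conjugate of $T_YP$.
\end{itemize}

\begin{lem}\label{Invariant}
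Let $z\in Z(P)$ be an involution, $x\in Z\setminus Y$ and $y\in Y$. Then some involution $z'$ commuting with $z$ has as its fixed set a circle $Y'$ through $x$ and $y$. For any such $z'$ we have $|Y\cap Y'|=2$, and $z'$ is $C(z)$-conjugate to an element $\theta r$ with $r\in P$.
\end{lem}
\proof
Take a Sylow $2$-subgroup of $\Gamma_{\{x,x^z,y\}}$ containing $z$. By $(a)$ and $(b)$ it meets $\Gamma_{x,x^z,y}$ nontrivially, so $z$ centralizes an involution $z'$ fixing these three points. By $(c)$, $Y'=\Fix(z')$ is a circle.

The involution $z$ acts nontrivially on $Y'$, so it fixes exactly two of its points. Thus $|Y\cap Y'|=2$, and $z'$ induces an involution on $Y$. Finally $C(z)\leq\Gamma_Y$ is doubly transitive on $Y$, and $T_YP$ is a Sylow $2$-subgroup of $C(z)_{0,\infty}$.
\qed

\begin{lem}\label{Standard}
For every circle $Y$ we have $T_Y\cap P\neq1$.
\end{lem}
\proof
Suppose not, so that $\theta^2=1$. Let $z\in Z(P)$ be an involution, and take $z'=\theta r$ and $Y'$ as in Lemma \ref{Invariant}, with $Y\cap Y'=\{0,\infty\}$. Then $w$ centralizes $z'$, so it acts on $Y'$, exchanging $0$ and $\infty$. The group $C_P(r)=C_P(z')$ acts faithfully on $Y'$ by homotheties. Hence $w$ both inverts and centralizes it, and $C_P(r)=\<z\>$. So $r\in\<z\>$ and $P=\<z\>$. In particular $C(z)$ has Pr\"ufer $2$-rank $1$.

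Let $x$ be a fixed point of $w$ on $Y'$. Then $x\notin Y$. Let $E$ be the group induced on $Y$ by $C(z)_x$. By Lemma \ref{Invariant}, each point of $Y$ is fixed by an involution of $E$. The images of $z'$ and $w$ generate a four-group, so $E$ fixes no point. By Lemma \ref{SubPGL}, $C(z)_x$ contains a $2$-torus $S$ acting nontrivially on $Y$.

Now $S$ fixes $x$ and two points of $Y$, so $Y''=\Fix(S)$ is a circle. The involution $z$ stabilizes $Y''$ and fixes two of its points. By $(*)$ it centralizes a $2$-torus acting nontrivially on $Y''$. So $C(z)_{Y''}$ has Pr\"ufer $2$-rank at least $2$, a contradiction.
\qed

Thus $\theta$ has order $4$, and $\theta^2$ is a central involution of $T_YP$ with fixed set $Y$. We call its $\Gamma_Y$-conjugates the {\em principal} involutions of $Y$.

\begin{lem}\label{RankTwo}
Let $z$ be a principal involution of $Y$, $x\in Z\setminus Y$ and $y\in Y$. There is a maximal $2$-torus $T$ of $\Gamma$, of Pr\"ufer rank $2$ and with involutions $z,z',zz'$, such that:
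\begin{itemize}
\item[$(1)$] $Y'=\Fix(z')$ is a circle through $x$ and $y$, and $|Y\cap Y'|=2$;
\item[$(2)$] some subtorus of $T$ fixes $Y'$ pointwise and acts nontrivially on $Y$;
\item[$(3)$] on each of $Y$ and $Y'$, the group $C\o(T)$ induces the full pointwise stabilizer of $Y\cap Y'$ in $\PGL_2$;
\item[$(4)$] some element of $C\o(z)$ exchanges the two points of $Y\cap Y'$ and conjugates $z'$ to $zz'$.
\end{itemize}
Moreover $Z=X$ and $\Gamma=G$, and all involutions of $G$ are conjugate and principal.
\end{lem}
\proof
We may assume $z=\theta^2$. Take $Y'$ from Lemma \ref{Invariant}. By $(*)$ applied to $Y'$, we may choose $z'$ principal, and lying in a $2$-torus which centralizes $z$. After conjugating in $C(z)$ we have $z'=\theta r$ and $Y\cap Y'=\{0,\infty\}$. Then $T_Y$ centralizes $z'$, and $(z')^w=\theta^{-1}r=zz'$. This gives $(4)$.

Each of $z$ and $z'$ lies in a $2$-torus of $C(z,z')$ and is central in that group. So both lie in a maximal $2$-torus $T$ of $C(z,z')$, which is then maximal in $\Gamma$. It acts by homotheties on $Y$ and on $Y'$, and by $(c)$ it is faithful on $Y\cup Y'$. So its Pr\"ufer rank is $2$, and $(2)$ follows. Frattini arguments in the stabilizers of $(Y,0,\infty)$ and $(Y',0,\infty)$ give $(3)$.

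By $(4)$ and the symmetry between $z$ and $z'$, the three involutions of $T$ are conjugate in $\Gamma\o$. Principal involutions lie in $2$-tori, so they are all conjugate in $\Gamma\o$. Hence $\Gamma\o$ is transitive on circles, and by $(a)$ and $(b)$ it is triply transitive on $Z$. It is not standard, since $z$ has infinitely many fixed points. By minimality $Z=X$ and $\Gamma=G$. The last claim follows from Fact \ref{Conn}$(3)$.
\qed

\subsection{Elimination of circles}

\begin{lem}\label{Orbits}\
\begin{itemize}
\item[$(1)$] $D$ has no four-subgroup.
\item[$(2)$] The pairs $(i,x)$, with $i$ an involution and $x\notin\Fix(i)$, are all conjugate.
\item[$(3)$] Let $E(i,x)$ be the group induced by $C(i)_x$ on $\Fix(i)$. Then $E(i,x)=\PGL_2(K)$, or $E(i,x)$ fixes a point and contains all translations fixing that point.
\end{itemize}
\end{lem}
\proof
$(1)$ Suppose $V=\<z,z^*\>\leq D$ is a four-group. By $(c)$ its involutions fix the same circle $Y$. As $z^*$ is conjugate in $C(z)_{(Y)}$ to an element of $P$, the involution $z$ lies in a $2$-torus of $C(V)$. By symmetry so does $z^*$. Hence $V$ lies in a maximal $2$-torus. But by Lemma \ref{RankTwo}$(1)$ the four-subgroup of such a torus fixes only two points.

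$(2)$ Maximal $2$-tori of $C(z)$ are conjugate. By Lemma \ref{RankTwo}$(4)$, the involutions $z'$ obtained for different points $x$ are therefore conjugate in $C(z)$. By Lemma \ref{RankTwo}$(3)$, $C(z,z')$ is transitive on $Y'\setminus Y$.

$(3)$ By Lemma \ref{RankTwo}$(2)$, each point of $\Fix(i)$ is fixed by a nontrivial $2$-torus of $E(i,x)$. This excludes the stabilizer of a pair in Lemma \ref{SubPGL}.
\qed

\noindent{\bf Proof of Theorem \ref{NoInv}.}
Take $z$, $T$ and $j=z'$ as in Lemma \ref{RankTwo}, with circles $Y=\Fix(z)$ and $Y'=\Fix(j)$. Choose new coordinates on $Y$ such that $Y\cap Y'=\{1,-1\}$. Then $j$ acts on $Y$ as $x\mapsto1/x$. We take $D=G_{0,1,\infty}$ in these coordinates, so that $j$ normalizes $D$. The group $R=C_D(z)$ is the kernel of the action of $C(z)$ on $Y$. Since $0^j=\infty$, we have $C_D(j)=C(j)_{0,1}$, and likewise for $jz$.

\medskip\noindent
{\em Case 1: the groups $E(i,x)$ are $\PGL_2(K)$.}
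Then $C(z)=R\,C(z)_x$ for $x\notin Y$, so $R$ is transitive on $X\setminus Y$.

Each $D$-orbit meets $Y$ in at most one point. Indeed, suppose that $y$ and $y^g$ lie in $Y$, with $g\in D$. By Lemma \ref{Factor}, $z^{ge}=z$ for some $e\in D$ fixing $y^g$. Then $ge\in R$, so $y=y^{ge}=y^g$.

Consequently the orbit of any point of $Y$ moved by $D$ contains $X\setminus Y$, and there is at most one such point. By Lemma \ref{Circles}$(3)$, $D$ fixes $Y$ pointwise. But $C_D(j)$ is transitive on $Y'\setminus\{1\}$, so it moves $-1$. This is a contradiction.

\medskip\noindent
{\em Case 2: the groups $E(i,x)$ fix a point.}
As $z\in C(j)_0$, the point fixed by $E(j,0)$ is $1$ or $-1$. By Lemma \ref{RankTwo}$(3)$ and $(4)$, some element of $C(z)$ conjugates $j$ to $jz$ and acts on $Y$ as $x\mapsto-x$. So after interchanging $j$ and $jz$ if necessary, $E(j,0)$ fixes $1$ and $E(jz,0)$ fixes $-1$.

Then $C_D(z)$ and $C_D(jz)$ fix $-1$, while $C_D(j)$ is transitive on $Y'\setminus\{1\}$. By Lemma \ref{Factor}, the $D$-orbit of $-1$ is $Y'\setminus\{1\}$. Hence $R$ stabilizes $\Pi=Y'\setminus\{1,-1\}$.

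Let $x\in\Pi$. As $j\in C(z)_x$, the group $E(z,x)$ contains all translations of $Y$ fixing one of the points $\pm1$. Let $A$ be the preimage in $C(z)$ of this translation group. Then $A=A_xR$, so $x^A=x^R\subseteq\Pi$. The group $C(T)$ normalizes $A$ and is transitive on $\Pi$, so $A$ stabilizes $\Pi$.

For $a\in A$ the involution $j^a$ therefore fixes $\Pi$ pointwise. By Lemma \ref{Circles}, $(Y')^a=Y'$. So $A$ stabilizes $Y\cap Y'=\{1,-1\}$, which is absurd for a group inducing all translations.
\qed

\section{Stabilizers without involutions}\label{SUniq}

By Theorem \ref{NoInv}, Proposition \ref{TwoPoints} and Fact \ref{Conn}$(3)$, every nontrivial $2$-element fixes exactly two points. Take $T\leq H$ and $j$ as in Lemma \ref{NoTorus}. The involutions of $T$ commute with $j$, and together with $1$ they act semiregularly on the two points fixed by $j$. So $T$ has Pr\"ufer rank $1$. This proves Theorem \ref{ThMin}$(1)$.

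\subsection{Uniqueness Theorem}

The next theorem says that a nilpotent stabilizer is attached to a whole infinite set of points, and not just to a triple.

\begin{theo}\label{Uniq}
If $D\o$ is nilpotent, then $\Fix(D)$ is infinite.
\end{theo}
\proof
Suppose first that $D$ is finite. Then $C_H(j)$ is finite, because it permutes the two points of $\Fix(j)$. So $j$ inverts $H\o$, and $T$ is characteristic in the abelian group $H\o$. The group $D$ has odd order, so it centralizes $T$ and fixes the infinite orbit $1^T$.

Now let $D$ be infinite. Let $U$ be the maximal decent torus of $D\o$ if this is nontrivial. Otherwise let $U$ be its maximal $p$-unipotent subgroup, if this is nontrivial for some $p$. In the remaining case $D\o$ is torsion-free, and we let $U=D\o$. Write $U_\tau$ for the corresponding subgroup of $G_\tau$.

It suffices to show that $\Fix(U)$ is infinite. For then $N(U)$ induces a standard group on it, by Fact \ref{Witt} and minimality, and $D$ fixes it pointwise. If $U$ is a decent torus, it commutes with a maximal $2$-torus, which has an infinite orbit on $\Fix(U)$. So suppose that we are in one of the other two cases, and that $\Fix(U)$ is finite.

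Call a definable subgroup fixing three points {\em admissible} if it is a $p$-group in the second case, or connected in the third. Let $Z$ be minimal among the infinite fixed sets of admissible subgroups; $X=\Fix(1)$ is one such set. Let $A$ be a maximal admissible subgroup of $G_{(Z)}$. Then $\Fix(A)=Z$, and any larger admissible subgroup has a finite fixed set. Put $M=N\o(A)$, and let $\tau$ be any triple in $Z$.

In the second case $AU_\tau$ is nilpotent by Fact \ref{Nilp}$(3)$, and $U_\tau\not\leq A$. By the normalizer condition, the $p$-unipotent factor of $M_\tau\o$ is not contained in $A$. So generically, an element $g$ of $M_\tau\o$ has its $p$-component $g_p$ outside $A$. Then $A\<g_p\>$ is admissible and $g_p\in d(g)$, so $g$ fixes only finitely many points of $Z$.

In the third case the normalizer condition gives $A<M_\tau\o$. For $g\in M_\tau\o\setminus A$ the group $A\,d(g)$ is torsion-free, hence connected and admissible. Again $g$ fixes only finitely many points of $Z$.

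So Lemma \ref{Count} applies to $M$ acting on $Z$. The group $M$ has an involution, hence a nontrivial $2$-torus, and this torus fixes three points. This contradicts Theorem \ref{NoInv}.
\qed

\subsection{Identification}

\begin{theo}\label{Ident}
$\Fix(D)$ is finite.
\end{theo}
\proof
Suppose that $Y=\Fix(D)$ is infinite, and call its conjugates {\em circles}. By Fact \ref{Perm}$(2)$ we have $D\neq1$, so $Y\neq X$. Every triple lies on a unique circle, and $G_Y=N(D)$ induces a standard group $\PGL_2(K)$ on $Y$.

\medskip\noindent
{\em Step 1: $G_Y=L\times D$ with $L\simeq\PGL_2(K)$.}
Let $z$ be an involution fixing $0$ and $\infty$, and let $x$ be another point. The circle through $0,x,x^z$ is $z$-invariant. It contains two fixed points of $z$, so it is the circle through $0,\infty,x$, and $z$ acts on it as $x\mapsto-x$. Hence each pair of points is fixed by exactly one involution.

The involutions attached to pairs in $Y$ therefore commute with $D$, so $C(D)$ induces $\PGL_2(K)$ on $Y$, with central kernel. Let $L$ be the derived subgroup of $C\o(D)$. By Fact \ref{Alg}$(4)$ and Theorem \ref{NoInv}, $L$ is faithful on $Y$.

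We may assume that $T\leq\Theta=L\cap H\simeq K^\times$, and that $j\in L$ is the map $x\mapsto1/x$.

\medskip\noindent
{\em Step 2: $T$ is central in $H$.}
Let $T_r\leq T$ have order $2^r$. We know that $T_1$ is central. Suppose that $T_r$ is central, with $r\geq1$. An element of $H$ centralized by $j$ modulo $T_r$ permutes the fixed points of the involutions in $jT_r$. These are at least four points of $Y$, so the element lies in $\Theta\times D$. Hence the centralizer of $j$ in $H\o/T_r$ is
$$(T_{r+1}/T_r)\times(D\cap H\o).$$
This group is not connected and has a unique involution $\bar t$. By Lemma \ref{Bray}, $\bar t^{\,h}=\bar t$ for $h$ in a generic subset of $H\o$, and so for all $h\in H\o$. Thus $H\o$ normalizes the finite group $T_{r+1}$, and so centralizes it. As $H=H\o D$, the group $T_{r+1}$ is central in $H$.

\medskip\noindent
{\em Step 3: $B$ has a regular abelian normal subgroup.}
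Let $t\in T$ have order $4$. By Step 2 we may define $t_x=t^b$, where $b\in B$ maps $0$ to $x$. Put $\Delta=t^B$, $z_x=t_x^2$, and let $I$ be the set of the involutions $z_x$.

For $x\neq y$, both $t_x$ and $t_y$ lie in the conjugate of $L$ attached to the circle through $x,y,\infty$. On the corresponding affine line they are homotheties with centers $x$ and $y$ and the same ratio $\sqrt{-1}$. Therefore $\Delta\Delta\subseteq I$. Moreover $\Delta^{-1}\Delta$ and $II$ are the same set $U$, namely the union of the translation groups of the circles through $\infty$. As $\Delta$ is a conjugacy class,
$$UU=\Delta^{-1}\Delta^{-1}\Delta\Delta\subseteq II=U.$$
So $U$ is a definable normal subgroup of $B$.

Suppose that $z_az_b$ fixes $x\neq\infty$. Then either $a=x=b$, or both $a$ and $b$ are the midpoint of $x$ and $x^{z_a}$ on the affine line through these points. So $U$ is semiregular on $X\setminus\{\infty\}$. Its subset $z_0I$ is already transitive. Hence $U=z_0I$ is regular, inverted by $z_0$, and abelian.

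\medskip\noindent
{\em Step 4: linearization.}
Identify $X\setminus\{\infty\}$ with $U$, written additively. Then $H$ is a group of automorphisms of $U$, transitive on the nonzero vectors. The ring $k=\mathrm{End}_H(U)$ is a division ring. It is definable, since its elements are determined by the image of one vector. It contains $T$, so it is an algebraically closed field, and $\dim_kU$ is finite.

For $c\neq0$, the circle through $0,c,\infty$ consists of $\infty$ and the subspace $C_U(H_c)$. On this subspace $k$ commutes with the homotheties of the circle, so by Fact \ref{Alg}$(1)$ it is the field of the circle. Thus $C_U(H_c)=kc$. The involution $j_c$ fixing $\pm c$ centralizes $H_c$ and maps $\lambda c$ to $\lambda^{-1}c$. Since $j_cj\in H$ is linear, $(\lambda c)^j=\lambda^{-1}c^j$ for all $c\neq0$ and $\lambda\in k^\times$.

So as permutations of $X$, the scalars are inverted by $j$. They normalize $U$, hence also $U^j$, and hence the group $\<U,U^j\>$, which contains $L$. It follows that $\lambda^2=jj^\lambda\in H$. All scalars therefore lie in $H$.

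Let $b\neq0$. The linear map $jj_b$ has an eigenvector $c$, with eigenvalue $\lambda$. Then $g=jj_b\lambda^{-1}\in H_c$ is inverted by $j$ and centralized by $j_c$, so $jj_c\in H$ inverts $g$. If $g\neq1$, then $g\neq g^{-1}$, and some $2$-element of $d(jj_c)$ inverts $g$. But the $2$-elements of $H$ are central, by Lemma \ref{NoTorus} and Step 2. Hence $g=1$ and $j_b=j\lambda$. This involution has its fixed points on $Y$, so $b\in Y$. Thus $X=Y$, a contradiction.
\qed

\subsection{Conclusions}

\noindent{\bf Proof of Theorems \ref{ThMin} and \ref{Th3}.}
Theorem \ref{ThMin}$(1)$ was proved at the beginning of this section. Part $(2)$ is Theorem \ref{Ident}, and $(3)$ follows from it by Theorem \ref{Uniq}. If a group as in Theorem \ref{Th3} were not standard, then the subaction given by Theorem \ref{ThMin} would provide a connected nonnilpotent section of its three-point stabilizer without involutions.
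\qed

\end{document}
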